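\documentclass{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{\mathbb{A}}
\DeclareMathOperator{\skel}{Skel}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Int}{int}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{All Liouville domains are stably Weinstein}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every Liouville domain becomes Weinstein when a suitable symplectic divisor is drilled out, and that after stabilization the divisor can be restored using flexible handles. As an application, for every $m\geq 1$ the product of a $2n$-dimensional Liouville domain $W$ with a $2m$-ball is Liouville homotopic to a Weinstein domain if and only if $W$ has the homotopy type of a CW-complex of dimension at most $n+m$. This extends a theorem of Breen and Christian from torus bundle domains to all Liouville domains. We also show that the statement fails for $m=0$ whenever $2n\geq 8$.
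\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Liouville versus Weinstein}
A \emph{Liouville domain} $(W,\lambda)$ is a compact manifold with a $1$-form such that $\omega=d\lambda$ is symplectic and the vector field $X_\lambda$, given by $\iota_{X_\lambda}\omega=\lambda$, is outwardly transverse to $\partial W$. It is \emph{Weinstein} if $X_\lambda$ is gradient-like for a Morse function having $\partial W$ as a regular level set. A \emph{Liouville homotopy} is a smooth path of Liouville structures on the compact manifold $W$. We say that a domain is \emph{of Weinstein type} if it is Liouville homotopic to a Weinstein domain, and \emph{of flexible type} if the latter can be taken flexible in the sense of \cite{CE}.

A Weinstein domain of dimension $2n$ is built from handles of index at most $n$. The domains of McDuff \cite{McD}, Mitsumatsu \cite{Mit}, Massot--Niederkr\"uger--Wendl \cite{MNW}, and Huang \cite{Hua} have homology above the middle dimension, so they are not of Weinstein type. It is natural to ask whether topology is the only obstruction.

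\begin{question}[{\cite[Question 1.2]{BC}}]\label{q:unstable}
If a $2n$-dimensional Liouville domain is homotopy equivalent to a CW-complex of dimension at most $n$, is it of Weinstein type?
\end{question}

\subsection{Stabilizations}
The \emph{$m$-fold stabilization} of $W$ is $W\times\D^{2m}$, where the ball has its radial Liouville form. Stabilizing raises the middle dimension and leaves the homotopy type alone, so it eventually removes the topological obstruction. It has no effect on the dynamics along the \emph{skeleton} $\skel(W)$, the set of points whose forward Liouville trajectories never leave $W$.

\begin{question}[{\cite[Question 1.3]{BC}}]\label{q:stable}
Does every Liouville domain have a stabilization of Weinstein type?
\end{question}

Two earlier results are closest to ours. Building on Eliashberg--Gromov \cite{EG}, Eliashberg--Ogawa--Yoshiyasu \cite{EOY} proved that if the completion $\widehat W$ of $W^{2n}$ has Morse type at most $n+1$, then $\widehat W\times\C$ is symplectomorphic to a flexible Weinstein manifold. The symplectomorphism comes from an infinite telescope. It does not yield a homotopy of domains, and the comparison of the contact boundaries was left open \cite[Remark 1.2(2)]{EOY}. The distinction matters, since a completion does not even determine the diffeomorphism type of the boundary \cite{Cou}. For domains, Breen and Christian \cite{BC} showed that a single stabilization makes each of Huang's torus bundle domains Weinstein. They use local modifications of the Liouville flow together with the explicit global dynamics of those examples.

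\subsection{Drilling and refilling}
Our approach needs no knowledge of the dynamics of $X_\lambda$. As a toy case, let $W$ be a surface and consider a disk on which $\lambda=\frac12r^2\,d\theta$. We may replace this disk by an annulus with the form $p(r)\,d\theta$, where $p$ is increasing and is negative on the inner circle. The result is a new Liouville domain $V$, and the flow outside the disk has not changed. To recover $W$ from $V$ we must attach a $2$-handle. This cannot be a Weinstein handle in dimension $2$, but it can be one after stabilization.

In general we drill along a symplectic divisor $D\subset W$. Our first result says that $D$ can be chosen so that $V$ is of Weinstein type. We write $\cd W\leq j$ if the cohomology of $W$ with arbitrary local coefficients vanishes in degrees above $j$.

\begin{theorem}\label{thm:divisor}
Let $(W,\lambda)$ be a connected Liouville domain of dimension $2n\geq4$. After a Liouville homotopy, there are a connected Liouville domain $(D,\lambda_D)$ of dimension $2n-2$, a disk $\Delta=\{re^{i\theta}:r\leq r_0\}$, and an embedding $D\times\Delta\subset W$ meeting $\partial W$ in $\partial D\times\Delta$, with the following properties.
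\begin{enumerate}
\item (Product form)

\noindent On $D\times\Delta$ we have $\lambda=\lambda_D+\frac K2r^2\,d\theta$ for a constant $K>0$.

\item (Weinstein complement)

\noindent There are $\delta\in(0,r_0)$ and $p\colon[\delta,r_0]\to\R$, with $p'>0$, $p(\delta)<0$, and $p=\frac K2r^2$ near $r_0$, such that
\[
V=W\setminus(D\times\{r<\delta\}),\qquad
\lambda_V=\begin{cases}\lambda_D+p(r)\,d\theta&\text{on }D\times\{\delta\leq r\leq r_0\},\\ \lambda&\text{elsewhere}\end{cases}
\]
is a Liouville domain of Weinstein type.

\item (Topology)

\noindent If $\cd W\leq n+1$, then $\cd D\leq n-1$.
\end{enumerate}
\end{theorem}

This is a version for Liouville domains of Giroux's theorem \cite{Gir} that Donaldson divisors in closed manifolds have Weinstein complements. Control at the boundary comes from work of Mohsen \cite{Moh}.

Next we refill $V\times\D^2$ with flexible Weinstein handles, and we must show that the result is equivalent to $W\times\D^2$. The two domains differ in a subdomain surrounding $D$, and by induction on dimension both versions of this subdomain are of flexible type. The rest of the skeleton, however complicated, is attached along an open contact submanifold of codimension two. Such submanifolds obey an $h$-principle, so one version of the subdomain can be exchanged for the other.

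The idea of combining flexible Weinstein structures with Gromov's $h$-principle in codimension two is taken from \cite{EOY}, where the symplectic form of that $h$-principle is used. The picture of $W\times\D^2$ as a stabilized divisor complement with handles attached was suggested by the Kaliman modifications of affine varieties studied in \cite{SS,McL}.

\subsection{Applications}
Our main theorem answers Question~\ref{q:stable}, with the optimal number of stabilizations.

\begin{theorem}\label{thm:main}
Let $W$ be a Liouville domain of dimension $2n\geq2$, and let $m\geq1$. The following are equivalent.
\begin{enumerate}
\item $W\times\D^{2m}$ is Liouville homotopic to a flexible Weinstein domain.
\item $W\times\D^{2m}$ is Liouville homotopic to a Weinstein domain.
\item $W$ is homotopy equivalent to a CW-complex of dimension at most $n+m$.
\end{enumerate}
\end{theorem}

Torus bundle domains are homotopy equivalent to closed $(n+1)$-manifolds, so the case $m=1$ contains the theorem of \cite{BC}. By Gray stability, it also identifies $\partial(W\times\D^2)$ with the contact boundary of the corresponding flexible domain, which settles the question in \cite{EOY}.

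\begin{corollary}\label{cor:main}
Let $n\geq2$. For every Liouville domain $W$ of dimension $2n$, the domain $W\times\D^{2n-2}$ is of flexible type. For each $n$ there is such a $W$ which is not of Weinstein type after fewer than $n-1$ stabilizations.
\end{corollary}

In particular, one stabilization suffices for every $4$-dimensional Liouville domain, including McDuff's examples and all those arising from Anosov flows.

Finally, the hypothesis $m\geq 1$ cannot be removed: the answer to Question~\ref{q:unstable} is no.

\begin{theorem}\label{thm:counter}
For every $n\geq4$ there is a $2n$-dimensional Liouville domain which is homotopy equivalent to a closed $(n-1)$-manifold and is not Liouville homotopic to a Weinstein domain.
\end{theorem}

For $n=4$, the example is the product of a $4$-dimensional torus bundle domain with Ramanujam's contractible surface. The obstruction comes from wrapped Floer theory. That the wrapped Floer theory of Anosov Liouville domains behaves differently from that of Weinstein domains was first observed by Cieliebak--Lazarev--Massoni--Moreno \cite{CLMM}. We do not settle Question~\ref{q:unstable} in dimensions $4$ and $6$.

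\subsection{Organization}
Section~\ref{sec:background} fixes conventions and states the $h$-principles we use. Theorem~\ref{thm:divisor} is proved in Section~\ref{sec:divisor}, and the exchange of subdomains is carried out in Section~\ref{sec:exchange}. These are combined in Section~\ref{sec:main} to prove Theorem~\ref{thm:main}. Section~\ref{sec:counter}, which can be read independently, proves Theorem~\ref{thm:counter}.

\section{Background}\label{sec:background}

\subsection{Deformations of Liouville domains}
We allow Liouville domains to have corners, provided that $X_\lambda$ points outward along every face. Equivalently, $\lambda\wedge(d\lambda)^{n-1}$ is a positive volume form on every face. Corners are rounded without comment. We write $W\simeq W'$ if the two structures are Liouville homotopic after pulling back by a diffeomorphism. Being of Weinstein or flexible type is invariant under $\simeq$.

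Every Liouville surface is of Weinstein type, and so is any product of domains of Weinstein type. The stabilization of a Weinstein domain is subcritical, hence flexible. A Morse function for which $X_\lambda$ is gradient-like can always be modified near $\partial W$ to be constant there, so we ignore that requirement. We use two further standard facts.

\medskip
\noindent\textbf{Germs.} Suppose that a diffeomorphism between neighborhoods of $\skel(W)$ and $\skel(W')$ matches the skeleta and the Liouville forms. Then $W\simeq W'$. Indeed, the backward flow shrinks $W$ into the given neighborhood, and the image in $W'$ is a subdomain whose complement is a piece of a symplectization.

\medskip
\noindent\textbf{Gluing.} Let $Y$ be a Liouville domain, $C$ a Liouville cobordism, and $g\colon\partial_-C\to\partial Y$ a coorientation-preserving contactomorphism. We form a Liouville domain $Y\cup_gC$ by multiplying the form on $C$ by a large constant and inserting a piece of the symplectization of $\partial Y$. Up to $\simeq$, the result is independent of the constant and is unchanged when $(Y,g)$ is deformed. By Gray stability, it follows that attaching a flexible Weinstein cobordism to a domain of flexible type gives a domain of flexible type.

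\subsection{Three $h$-principles}
The first is the existence theorem for flexible Weinstein structures. We state it in the local form in which it is proved: the handles are treated one at a time, and their attaching spheres are supplied by the $C^0$-dense $h$-principles for subcritical isotropic and loose Legendrian embeddings. We say that handles are attached \emph{along} an open set $O\subset\partial Y$ if each is attached within the part of the boundary obtained from $O$ by the preceding surgeries.

\begin{theorem}[{\cite[Theorem 13.1 and its proof]{CE}, \cite{Mur}}]\label{thm:existence}
Let $(Y,\Lambda)$ be a Liouville domain of dimension $2d\geq6$. Let $Y^+$ be obtained by attaching smooth handles of index at most $d$ along $O\subset\partial Y$, and let $\Omega$ be a nondegenerate $2$-form on $Y^+$ extending $d\Lambda$. Then the handles can be realized as Weinstein handles attached along $O$, so that each Legendrian attaching sphere has a loose chart in the part of the boundary obtained from $O$. The resulting symplectic form is homotopic to $\Omega$ through nondegenerate forms, by a homotopy supported near $\overline O$ and the handles.
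\end{theorem}

\begin{theorem}[{\cite[Theorems 14.3 and 14.5]{CE}}]\label{thm:uniqueness}
Let $\Lambda_0,\Lambda_1$ be flexible Weinstein structures on a domain of dimension at least $6$, and let $\Omega_t$ be a path of nondegenerate $2$-forms from $d\Lambda_0$ to $d\Lambda_1$. Then there is a Weinstein homotopy $\Lambda_t$ such that the path $d\Lambda_t$ is homotopic to $\Omega_t$ with fixed endpoints.
\end{theorem}

By concatenating paths, we obtain the same statement for structures of flexible type, with a Liouville homotopy in the conclusion.

A \emph{formal isocontact embedding} $(N,\xi_N)\to(M,\xi)$ is an embedding $f$ together with a path of monomorphisms $TN\to TM$ covering $f$. The path starts at $df$ and ends at a monomorphism which pulls back $\xi$, with its coorientation and conformal symplectic structure, to $\xi_N$.

\begin{theorem}[{Gromov \cite{Gro}, \cite[Theorem 12.3.1]{EM}; see \cite[Theorem A.5]{Sto} for the one-parameter form}]\label{thm:gromov}
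Let $N$ be an open contact manifold and $M$ a contact manifold with $\dim N\leq\dim M-2$. Any path of formal isocontact embeddings $N\to M$ joining two genuine isocontact embeddings is homotopic, with fixed endpoints, to a path of isocontact embeddings.
\end{theorem}

\section{Divisors and proof of Theorem~\ref{thm:divisor}}\label{sec:divisor}

Throughout this section $W$ is connected of dimension $2n\geq4$. For a function $s\colon W\to\C$ we write
\[
D=s^{-1}(0),\qquad s=re^{i\theta},\qquad\sigma=r\,dr\wedge d\theta,\qquad V_\delta=\{r\geq\delta\}.
\]
The form $\sigma$ is smooth on $W$, since it is the pullback of the area form of $\C$. In any fixed metric on $W$ we have $dr=O(1)$ and $d\theta=O(1/r)$.

\subsection{Drilling along a divisor}

\begin{definition}
A Liouville structure $\lambda$ on $W$ is \textbf{adapted} to $s$ if $\omega^{n-1}\wedge\sigma>0$ along $D$, and $\lambda\wedge\omega^{n-2}\wedge\sigma>0$ on $T\partial W$ along $D\cap\partial W$.
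\end{definition}

In this case $s$ and $s|_{\partial W}$ vanish transversely, and $D$ is a Liouville domain with the form $\lambda_D=\lambda|_{TD}$.

\begin{lemma}\label{lem:drill}
Let $\lambda$ be adapted to $s$, let $\tau\geq0$, and put $u=\delta^2/r^2$. For all sufficiently small $\delta$, the form
\[
\mu(\lambda,\tau)=\lambda+u\,(\tau\lambda-d\theta)
\]
is a Liouville structure on $V_\delta$. The bound on $\delta$ is uniform over compact families of pairs $(\lambda,\tau)$.
\end{lemma}

\begin{proof}
Write $\mu=\mu(\lambda,\tau)$ and $w=1+\tau u$, so that $1\leq w\leq1+\tau$ on $V_\delta$. Then $d\mu=w\omega+\kappa$, where
\[
\kappa=du\wedge(\tau\lambda-d\theta)=2ur^{-2}\bigl(\sigma+O(r)\bigr).
\]
Since $\kappa\wedge\kappa=0$ and $\mu\wedge\kappa=\lambda\wedge\kappa$, we find
\begin{align*}
(d\mu)^n&=w^n\omega^n+2nw^{n-1}ur^{-2}\bigl(\omega^{n-1}\wedge\sigma+O(r)\bigr),\\
\mu\wedge(d\mu)^{n-1}&=w^n\lambda\wedge\omega^{n-1}+2(n-1)w^{n-2}ur^{-2}\bigl(\lambda\wedge\omega^{n-2}\wedge\sigma+O(r)\bigr).
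\end{align*}
The term $-w^{n-1}u\,d\theta\wedge\omega^{n-1}$ has been absorbed in the last error, and the implied constants do not depend on $\delta$. Hence there is $r_1>0$, independent of $\delta$, such that where $\delta\leq r\leq r_1$ the first form is positive and the second is positive on $\partial W$. Where $r\geq r_1$ the same holds for small $\delta$, because there $\mu-\lambda=O(\delta^2)$ in $C^1$.

It remains to treat the face $r=\delta$, whose outward conormal is $-dr$. For any smooth $1$-form $\beta$ on $W$,
\begin{equation}\label{eq:face}
-dr\wedge(\beta-d\theta)\wedge(d\beta)^{n-1}=r^{-1}\bigl((d\beta)^{n-1}\wedge\sigma+O(r)\bigr).
\end{equation}
On this face $\mu$ restricts to $\beta-d\theta$ with $\beta=(1+\tau)\lambda$, and \eqref{eq:face} is positive for small $\delta$.
\end{proof}

When $\lambda$ is adapted to $s$, we fix a retraction $\pi$ onto $D$ such that $(\pi,s)$ identifies a neighborhood of $D$ with the product of $D$ and a disk, and such that $\partial W$ corresponds to the part lying over $\partial D$.

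\begin{lemma}\label{lem:normal}
Any $\lambda$ adapted to $s$ is homotopic, through adapted Liouville structures, to one which equals $\pi^*\lambda_D+\frac K2r^2\,d\theta$ near $D$ for some $K>0$.
\end{lemma}

\begin{proof}
We use two homotopies. Neither changes $\lambda|_{TD}$, so it is enough to check that they consist of Liouville structures. A large constant $K$, depending only on $\lambda$, $s$, $\pi$, and a cutoff profile, is specified in Step 2.

\medskip\noindent\emph{Step 1: Inflate the normal direction.}
Given small $\epsilon,r_1>0$, choose a function $g(r)$ which equals $\frac K2r^2$ near $0$, vanishes for $r\geq r_1$, and satisfies $0\leq g\leq\frac K2r^2$ and $g'\geq-\epsilon r$. For $\lambda_t=\lambda+tg\,d\theta$ with $t\in[0,1]$, we have
\begin{align*}
(d\lambda_t)^n&=\omega^n+nt\,\frac{g'}r\,\omega^{n-1}\wedge\sigma,\\
\lambda_t\wedge(d\lambda_t)^{n-1}&=\lambda\wedge\omega^{n-1}+(n-1)t\,\frac{g'}r\,\lambda\wedge\omega^{n-2}\wedge\sigma+O(Kr_1).
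\end{align*}
These are positive on $W$ and on $\partial W$, respectively, once $\epsilon$ and $r_1$ are small.

\medskip\noindent\emph{Step 2: Remove the remaining terms.}
The form $\gamma=\lambda-\pi^*\lambda_D$ vanishes on $TD$. So near $D$ we can write $\gamma=df+\gamma'$, where $f$ is linear on each normal disk and $\gamma'$ vanishes at the points of $D$. In particular $f$ and $\gamma'$ are $O(r)$. Fix a cutoff profile $\chi_0$ which equals $1$ near $0$ and is supported in $[0,1)$. Put $\chi=\chi_0(r/r_2)$, where $g=\frac K2r^2$ on $[0,r_2]$, and consider
\[
\lambda'_t=\lambda+g\,d\theta-t\bigl(d(\chi f)+\chi\gamma'\bigr),\qquad t\in[0,1].
\]
The form $\lambda'_1$ is as required near $D$. On $\{r\leq r_2\}$ we have $\lambda'_t=\beta+\frac K2r^2\,d\theta$ and $d\lambda'_t=\Omega+K\sigma$, where
\[
\beta=\lambda-t\chi\gamma-tf\,d\chi,\qquad\Omega=\omega-t\chi\,d\gamma-t\,d\chi\wedge\gamma'.
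\]
These two forms are bounded independently of $t$, $K$, and $r_2$. On the fibers of $s$ they agree with $\pi^*\lambda_D$ and $\pi^*d\lambda_D$ up to $O(r)$. Therefore
\begin{align*}
(d\lambda'_t)^n&=nK\bigl(\pi^*(d\lambda_D)^{n-1}\wedge\sigma+O(r)\bigr)+O(1),\\
\lambda'_t\wedge(d\lambda'_t)^{n-1}&=(n-1)K\bigl(\pi^*(\lambda_D\wedge(d\lambda_D)^{n-2})\wedge\sigma+O(r)\bigr)+O(1),
\end{align*}
with constants independent of $t$, $K$, and $r_2$. These are positive on $W$ and on $\partial W$ if we first choose $K$ large, then carry out Step 1, and finally choose $r_2$ small.
\end{proof}

\subsection{Donaldson divisors with boundary}
For an almost complex structure $J$ we write $d^Jf=-df\circ J$. We call $f$ \emph{$J$-convex} if $dd^Jf$ tames $J$. In this case the Liouville vector field $X$ of $d^Jf$ is gradient-like for $f$, since $df(X)=dd^Jf(X,JX)$. Moreover, nondegenerate critical points of $f$ have index at most $n$.

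Write $\lambda=\rho\,\alpha$ on a collar of $\partial W$, where $\alpha=\lambda|_{T\partial W}$, and extend $\rho$ to a function on $W$ which is less than $1$ in the interior. On the collar put $\xi=\ker\lambda\cap\ker d\rho$. Choose an $\omega$-compatible $J_0$ with $\lambda=d^{J_0}\rho$ on the collar. For a large integer $k$, let $L^k$ be the trivial Hermitian line bundle with connection $\nabla=d-ik\lambda$, and split $\nabla=\partial+\bar\partial$ using $J_0$. \emph{In this subsection, norms are taken in the metric $g_k=k\,\omega(\cdot,J_0\cdot)$ and constants are independent of $k$.}

\begin{theorem}[Donaldson \cite{Don}, Mohsen \cite{Moh}]\label{thm:DM}
There are $C,\eta>0$ such that, for every large $k$, the bundle $L^k$ has a section $s$ with the following properties:
\begin{enumerate}
\item $|s|+|\nabla s|+|\nabla^2s|\leq C$ and $|\bar\partial s|+|\nabla\bar\partial s|\leq Ck^{-1/2}$;
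\item $|\partial s|\geq\eta$ at all points of $W$ where $|s|\leq3\eta$;
\item $\bigl|(\partial s)|_\xi\bigr|\geq\eta$ at all points of $\partial W$ where $|s|\leq3\eta$.
\end{enumerate}
\end{theorem}

Here (1) and (2) come from Donaldson's construction, performed over the compact subset $W$ of its completion. Property (3) is then arranged by Mohsen's theorem on transversality along the Levi distribution of a compact real hypersurface (Section 2.2 of the arXiv version of \cite{Moh}). His perturbation can be taken small enough to preserve (2), after decreasing $\eta$.

As is customary in this theory, we perturb $J_0$ to make $s$ holomorphic near its zero set.

\begin{lemma}\label{lem:J}
For large $k$ there is an $\omega$-tame almost complex structure $J$, with $J-J_0=O(k^{-1/2})$ in $C^1$, such that:
\begin{enumerate}
\item $\nabla s$ is $J$-linear on $\{r\leq\eta\}$, and $\lambda=d^J\rho$ near $\partial W$;
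\item $\phi=-\log r$ is $J$-convex on $W\setminus D$, and $d^J\phi=k\lambda-d\theta$ on $\{0<r\leq\eta\}$.
\end{enumerate}
Moreover, $\lambda$ is adapted to $s$.
\end{lemma}

\begin{proof}
By the bounds on $\nabla s$ and $\nabla^2s$, we have $|(\partial s)|_\xi|\geq\eta/2$ at those points of $\{r\leq2\eta\}$ which lie within a small fixed distance of $\partial W$. Interpolate there between the right inverses of least norm of $\partial s$ and of $(\partial s)|_\xi$. This gives a complex-linear right inverse $v\colon L^k\to TW$ of $\partial s$ over $\{r\leq2\eta\}$ which is bounded in $C^1$ and takes values in $\xi$ near $\partial W$. Let $\chi(r)$ be a cutoff equal to $1$ for $r\leq\eta$ and supported in $r<2\eta$, and set
\[
\Theta=\id+\chi\,v\circ\bar\partial s,\qquad J=\Theta^{-1}J_0\Theta.
\]
Then $J-J_0=O(k^{-1/2})$ in $C^1$, so $J$ is tame. On $\{r\leq\eta\}$ we have $\nabla s=\partial s\circ\Theta$, which is $J$-linear. Near $\partial W$ the $J_0$-linear form $d\rho+i\lambda$ vanishes on $\xi$. It is therefore unchanged by composition with $\Theta$, and so it is $J$-linear. This proves (1).

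For (2), observe that
\[
\nabla s/s=-d\phi-i(k\lambda-d\theta).
\]
Where this form is $J$-linear we get $d^J\phi=k\lambda-d\theta$, and hence $dd^J\phi=k\omega$. On $\{r\geq\eta\}$ its $J$-antilinear part is $O(k^{-1/2})$ in $C^1$, so $dd^J\phi=k\omega+O(k^{-1/2})$. This tames $J$, because $k\omega$ is the fundamental form of $g_k$.

Along $D$ we have $ds=\nabla s$. This map is $J$-linear and surjective, and along $\partial D$ so is its restriction to $\xi$. Since $\omega$ tames $J$, both inequalities in the definition of an adapted form follow.
\end{proof}

We also need a Lefschetz hyperplane theorem.

\begin{lemma}\label{lem:lefschetz}
For large $k$, the space $W$ is obtained from $D$, up to homotopy, by attaching cells of dimension at least $n$.
\end{lemma}

\begin{proof}
Consider $f=\log r+k^{3/4}\rho$ on $W\setminus D$. Its very low sublevel sets, together with $D$, are tubular neighborhoods of $D$. Both $d\rho$ and $\nabla J$ are $O(k^{-1/2})$, and $\nabla d\rho=O(k^{-1})$. Thus $k^{3/4}dd^J\rho=O(k^{-1/4})$, and the formulas for $dd^J\phi$ above show that $-f$ is $J$-convex.

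At points of $\partial W$ with $0<r\leq\eta$, the form $df|_\xi=\operatorname{Re}(\nabla s/s)|_\xi$ is nonzero. At points of $\partial W$ with $r\geq\eta$, the form $d\log r$ is bounded, while $k^{3/4}d\rho$ is of order $k^{1/4}$ on the outward unit normal. In either case $df$ is positive on some outward-pointing vector. After a small interior perturbation, $f$ is therefore a Morse function which has a gradient-like vector field pointing outward along $\partial W$, and whose critical points have index at least $n$. The lemma follows by Morse theory.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:divisor}}
Fix $k$, $s$, and $J$ as above. From now on constants may depend on $k$.

\begin{proposition}\label{prop:complement}
For small $\delta$, the domain $(V_\delta,\mu(\lambda,k))$ is of Weinstein type.
\end{proposition}

\begin{proof}
The function $u/2=\frac12\delta^2e^{2\phi}$ is $J$-convex, and $d^J(u/2)=u\,d^J\phi$. Put $\mu_0=\lambda+d^J(u/2)$. By Lemma~\ref{lem:J}, this equals $\mu(\lambda,k)$ on $\{r\leq\eta\}$. On $\{r\geq\eta\}$ both forms are within $O(\delta^2)$ of $\lambda$ in $C^1$. So the straight line between them is a Liouville homotopy.

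Choose a convex nondecreasing function $h$ with $h'=1$ near $1$, such that $h'(\rho)$ is supported in the collar on which $\lambda=d^J\rho$. Then $d^J(h\circ\rho)=h'(\rho)\lambda$. The differential of this form is $h''(\rho)\,d\rho\wedge d^J\rho+h'(\rho)\,\omega$, which is nonnegative on complex lines. For $t\in[0,1]$ define
\[
\mu_t=a_t\lambda+d^J(u/2),\qquad a_t=1-t+t\,h'(\rho).
\]
Each $d\mu_t$ tames $J$ and so is symplectic. Near $\partial W$ we have $\mu_t=\mu_0$. On the face $r=\delta$, the form $\mu_t$ restricts to $\beta_t-d\theta$ with $\beta_t=(a_t+k)\lambda$. The forms $\beta_t$ do not depend on $\delta$, and $d\beta_t$ tames $J$, so $(d\beta_t)^{n-1}\wedge\sigma>0$ along $D$. By \eqref{eq:face}, the Liouville vector field points outward along this face for small $\delta$.

Thus $\mu_t$ is a Liouville homotopy. It ends at $d^J\psi$, where $\psi=h\circ\rho+u/2$ is $J$-convex. A small interior perturbation makes $\psi$ Morse, and then $d^J\psi$ is Weinstein.
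\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:divisor}]
By Lemma~\ref{lem:lefschetz}, $D$ is nonempty and connected. Lemma~\ref{lem:normal} gives a path of adapted structures from $\lambda$ to a structure $\lambda'$ which has the form (1) on some $D\times\Delta=\{r\leq r_0\}$. Apply Lemma~\ref{lem:drill} along this path and for $\tau\in[0,k]$. For small $\delta$, we see that $\mu(\lambda,k)$ is Liouville homotopic on $V=V_\delta$ to $\mu(\lambda',0)=\lambda'-u\,d\theta$.

Let $\zeta(r)$ be a nonincreasing cutoff equal to $1$ for $r\leq r_0/4$ and to $0$ for $r\geq r_0/2$, and put $\lambda_V=\lambda'-\zeta u\,d\theta$. This differs from $\mu(\lambda',0)$ only on $\{r\geq r_0/4\}$, where both forms are within $O(\delta^2)$ of $\lambda'$ in $C^1$. So the two are Liouville homotopic, and $\lambda_V$ is of Weinstein type by Proposition~\ref{prop:complement}. This proves (2), with $p=\frac K2r^2-\zeta\delta^2/r^2$.

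For (3), if $n=2$ then $D$ is a connected surface with boundary, so $\cd D\leq1$. If $n\geq3$, then $\pi_1(D)\to\pi_1(W)$ is an isomorphism by Lemma~\ref{lem:lefschetz}, so every local system $\mathcal L$ on $D$ extends to $W$. Excision and the Thom isomorphism turn the sequence of the pair $(W,V)$ into an exact sequence
\[
H^{j+1}(V;\mathcal L)\longrightarrow H^j(D;\mathcal L)\longrightarrow H^{j+2}(W;\mathcal L).
\]
For $j\geq n$, the first group vanishes by (2) and the last vanishes by hypothesis.
\end{proof}

\section{Exchanging flexible subdomains}\label{sec:exchange}

A homotopy of a subdomain extends to the whole domain, but it changes the map by which the complementary cobordism is attached. The next proposition gives a situation in which this change can be undone along the skeleton.

\begin{proposition}\label{prop:exchange}
For $i=0,1$, let $(Z_i,\Lambda_i)$ be a Liouville domain of dimension $2d\geq6$, let $Y_i\subset Z_i$ be a Liouville subdomain with smooth boundary, and put $S_i=\skel(Z_i)\setminus\Int Y_i$. Suppose that $Y_0$ together with a neighborhood of $S_0$ is identified with $Y_1$ together with a neighborhood of $S_1$, by a diffeomorphism under which $Y_0=Y_1=Y$ and $S_0=S_1=S$. Assume the following.
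\begin{enumerate}
\item (Thin attachment)

\noindent $S\cap\partial Y$ lies in a compact connected contact submanifold $N\subset\partial Y$ of codimension two with $\partial N\neq\emptyset$, and $\Lambda_0=\Lambda_1$ near $S\cup N$.

\item (Flexibility)

\noindent Both $(Y,\Lambda_0)$ and $(Y,\Lambda_1)$ are of flexible type.

\item (Formal agreement)

\noindent On $Y$, the forms $d\Lambda_0$ and $d\Lambda_1$ are joined by a path of nondegenerate $2$-forms which is constant near $N$.
\end{enumerate}
Then $Z_0\simeq Z_1$.
\end{proposition}

\begin{proof}
Put $M=\partial Y$. After enlarging $Z_i$ in its completion, we may write $Z_i=Y\cup C_i$ for a Liouville cobordism $C_i$. The constructions below are carried out on a slight open extension of $N$, which we also call $N$, and ambient isotopies are cut off outside a neighborhood of the original compact submanifold.

\medskip\noindent\emph{Step 1: Deform the subdomain.}
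Theorem~\ref{thm:uniqueness} gives a Liouville homotopy $\Lambda_t$ on $Y$ such that the loop $d\Lambda_t$ of nondegenerate forms on the bundle $TY|_N$ is contractible. Let $\xi_t$ be the induced contact structures on $M$. For a positively oriented nondegenerate form $\Omega$, the covectors $\alpha$ on $TM$ with $\alpha\wedge\Omega^{d-1}>0$ form a nonempty convex set. Hence $\xi_t$ is also a contractible loop of almost contact structures on the bundle $TM|_N$.

By Gray stability there is an isotopy $g_t$ of $M$ with $g_0=\id$ and $(g_t)_*\xi_0=\xi_t$. The family $(Y,\Lambda_t)\cup_{g_t}C_0$ shows that
\begin{equation}\label{eq:reglue}
Z_0\simeq(Y,\Lambda_1)\cup_{g_1}C_0.
\end{equation}

\medskip\noindent\emph{Step 2: Construct a formal isotopy.}
Both $g_1|_N$ and the inclusion are isocontact embeddings of $N$ into $(M,\xi_1)$. Choose a path $\Phi_t$ of automorphisms of $TM$, covering the identity, such that $\Phi_1=\id$ and $\Phi_t$ carries the almost contact structure $\xi_t$ to $\xi_1$. For each $t$, consider the embedding $g_t|_N$ together with the monomorphisms $\Phi_\tau\circ dg_t|_{TN}$, where $\tau$ decreases from $1$ to $t$. This is a formal isocontact embedding into $(M,\xi_1)$. For $t=1$ it is the genuine embedding $g_1|_N$.

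For $t=0$ it is the inclusion, equipped with the path $\Phi_\tau|_{TN}$. The map $\Phi\mapsto\Phi^{-1}(\xi_1)$, from automorphisms of $TM|_N$ to almost contact structures on $TM|_N$, is a fibration. The path $\Phi_\tau$ covers the contractible loop $\xi_\tau$. So it is homotopic, with fixed endpoints, to a path of automorphisms preserving $\xi_1$. All the corresponding monomorphisms are then isocontact, and shrinking the path to its initial point joins our formal embedding to the genuine inclusion.

We have thus joined the inclusion to $g_1|_N$ by formal isocontact embeddings whose underlying isotopy is, up to reparametrization, $g_t|_N$.

\medskip\noindent\emph{Step 3: Correct the gluing map.}
By Theorem~\ref{thm:gromov}, the isotopy $g_t|_N$ is homotopic with fixed endpoints to an isocontact isotopy. Extend the reverse of this isotopy to a contact isotopy $h_t$ of $(M,\xi_1)$, as in \cite[Section 2.6]{Gei}. Then $g=h_1\circ g_1$ fixes $N$ pointwise.

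The map $g$ is the endpoint of a smooth isotopy from the identity, along which $N$ traces out a contractible loop of embeddings. Hence the automorphism which $dg$ induces on the normal bundle of $N$ is homotopic to the identity. This bundle has rank two, so the homotopy may be taken through symplectic automorphisms. By the neighborhood theorem for contact submanifolds \cite[Theorem 2.5.15]{Gei}, applied with a parameter, a further contact isotopy makes $g$ the identity near $N$. Since $g$ is contact isotopic to $g_1$, we obtain from \eqref{eq:reglue} that
\[
Z_0\simeq(Y,\Lambda_1)\cup_gC_0.
\]

\medskip\noindent\emph{Step 4: Compare germs.}
We also have $Z_1\simeq(Y,\Lambda_1)\cup_{\id}C_1$, and we use the same scaling constant in both gluings. In each glued domain, the skeleton is the union of $\skel(Y,\Lambda_1)$, the set $S$, and the backward trajectories of $S\cap M\subset N$. So it has a neighborhood made up of $(Y,\Lambda_1)$, the inserted cylinder over a neighborhood of $N$, and a neighborhood of $S$ in $C_i$. By (1), and because $g=\id$ near $N$, these pieces and their gluings are the same in the two domains. The skeleta therefore have isomorphic germs, and $Z_0\simeq Z_1$.
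\end{proof}

\section{Liouville domains are stably Weinstein}\label{sec:main}

For the sake of the induction, we allow an additional Weinstein factor.

\begin{proposition}\label{prop:induction}
Let $W$ be a Liouville domain of dimension $2n\geq2$ with $\cd W\leq n+1$, and let $B$ be a domain of Weinstein type of dimension $2b\geq0$. Then $W\times B\times\D^2$ is of flexible type.
\end{proposition}

We argue by induction on $n$, for all $B$ at once, and we may assume that $W$ and $B$ are connected. If $n=1$, then $W\times B$ is of Weinstein type, so its stabilization is of flexible type. Suppose then that $n\geq2$, and put $d=n+b+1\geq3$. Apply Theorem~\ref{thm:divisor} to $W$, and let $\A=\{\delta\leq r\leq r_0\}$ be the annulus with Liouville form $p(r)\,d\theta$.

\subsection{Identifying the subdomains}
Set
\[
Z_0=W\times B\times\D^2,\qquad Z_V=V\times B\times\D^2.
\]
The parts of $\skel(W\times B)$ and $\skel(V\times B)$ lying over $D\times\Delta$ project to compact subsets of the interior of $D\times B$. Shrink $D\times B$ slightly and round its corners, to obtain a Liouville domain $G_0$ which contains these subsets in its interior. In the same way, shrink $D\times B\times\D^2$ to a smooth Liouville domain $(G,\lambda_G)$ containing $G_0\times\{0\}$ in its interior. After reordering factors, we have subdomains
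\[
Y_0=G\times\Delta\subset Z_0,\qquad Y_V=G\times\A\subset Z_V,
\]
whose corners we round away from $G_0\times\{0\}\times\Delta$. Finally, let
\[
N=G_0\times\{0\}\times\partial\Delta.
\]
This is a connected submanifold of codimension two in $\partial Y_0$, with nonempty boundary. It is a contact submanifold, since the Liouville form restricts to $\lambda_{G_0}+\frac K2r_0^2\,d\theta$.

The domain $Z_V$ is of flexible type because $V$ is of Weinstein type. We also have
\[
Y_0\simeq D\times(B\times\Delta)\times\D^2,\qquad Y_V\simeq D\times(B\times\A)\times\D^2.
\]
Since $\dim D=2n-2$ and $\cd D\leq n-1$, both are of flexible type by the inductive hypothesis.

\subsection{Refilling with flexible handles}
As a smooth manifold, $Y_0$ is the union of $Y_V$ and $G\times\Delta'$, where $\Delta'=\{r\leq\delta\}$.

\begin{lemma}\label{lem:handles}
The manifold $G\times\Delta'$ is obtained from a collar of $G\times\partial\Delta'$ by attaching handles of index at most $d$.
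\end{lemma}

\begin{proof}
We have $\dim G=2d-2$. Since $B$ is homotopy equivalent to a complex of dimension at most $b$, we also have $\cd G\leq n-1+b=d-2$. The manifold $D\times B$ has a spine of positive codimension, so $G$ has a spine of codimension at least three. Hence $\partial G$ is connected and $\pi_1(\partial G)\to\pi_1(G)$ is an isomorphism. By Poincar\'e--Lefschetz duality,
\[
H_j(G,\partial G;\Z[\pi_1G])\cong H^{2d-2-j}(G;\Z[\pi_1G])=0\qquad\text{for }j\leq d-1.
\]
By the Hurewicz theorem, the pair $(G,\partial G)$ is $(d-1)$-connected, and so is $(G\times\Delta',\partial G\times\Delta')$.

We now use Wall's theorem \cite[Theorem 3]{Wal}. It says that if a cobordism $E$ between compact manifolds with boundary, trivial along its side, is $\ell$-connected relative to one end and $\ell\leq\dim E-4$, then $E$ is built on that end from handles of index greater than $\ell$. As $d-1\leq2d-4$, the manifold $G\times\Delta'$ is built on $\partial G\times\Delta'$ from handles of index at least $d$. The dual decomposition is the one we want.
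\end{proof}

Extend the area form $dp\wedge d\theta$ from $\A$ to an area form $\varpi$ on $\Delta$, and put $\Omega=d\lambda_G+\varpi$. This is a nondegenerate form on $Y_0$ which extends the symplectic form of $Y_V$. Linear interpolation between $\varpi$ and $Kr\,dr\wedge d\theta$ joins $\Omega$ to the symplectic form of $Y_0$, by a path which is constant near $\{r=r_0\}$.

Apply Theorem~\ref{thm:existence} to $\Omega$ and the handles of Lemma~\ref{lem:handles}. We obtain Weinstein handles attached to $Y_V$ along an open subset $O$ of the face $G\times\{r=\delta\}$. The set $O$ is also open in $\partial Z_V$, so we may attach the same handles to $Z_V$. Call the resulting domains
\[
Y_1=Y_V\cup(\text{handles})\ \subset\ Z_1=Z_V\cup(\text{handles}).
\]
The loose charts lie in the part of the boundary obtained from $O$, which the two domains share. Hence both $Y_1$ and $Z_1$ are of flexible type. By construction there is a diffeomorphism $Y_0\to Y_1$, equal to the identity near $\{r=r_0\}$, under which the two symplectic forms are joined by a path of nondegenerate forms that is constant near $\{r=r_0\}$.

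\subsection{Verifying the exchange criteria}

\begin{proof}[Proof of Proposition~\ref{prop:induction}]
Since $Z_1$ is of flexible type, it suffices to apply Proposition~\ref{prop:exchange} to $Y_0\subset Z_0$ and $Y_1\subset Z_1$. We have just checked conditions (2) and (3), so it remains to compare the skeleta.

Let $U=W\setminus(D\times\{r<r_0\})$. The forms $\lambda$ and $\lambda_V$ agree near $U$, and their Liouville vector field points into $U$ along $\{r=r_0\}$. A forward trajectory can therefore leave $U$ only through $\partial W$. It follows that $\skel(W)\cap U=\skel(V)\cap U$. The skeleton of $Z_1$ is the union of $\skel(Z_V)$ and the stable manifolds of the zeros in the new handles. These stable manifolds lie in $\Int Y_1$, because $Y_1$ is a Liouville subdomain. By the choice of $G_0$, we conclude that
\[
\skel(Z_0)\setminus\Int Y_0=(\skel(W)\cap U)\times\skel(B)\times\{0\}=\skel(Z_1)\setminus\Int Y_1,
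\]
and that this set $S$ meets $\partial Y_0$ inside $N$. The diffeomorphism $Y_0\to Y_1$ extends by the identity near $S$, and the two Liouville forms agree near $S\cup N$. This is condition (1), so $Z_0\simeq Z_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (1) implies (2), and (2) implies (3) by the bound on the indices of Weinstein handles. If (3) holds, then $W'=W\times\D^{2m-2}$ has dimension $2(n+m-1)$ and $\cd W'\leq n+m$. Proposition~\ref{prop:induction}, with $B$ a point, shows that $W\times\D^{2m}\simeq W'\times\D^2$ is of flexible type.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Every component of $W$ has nonempty boundary, so $W$ is homotopy equivalent to a complex of dimension at most $2n-1$. Thus Theorem~\ref{thm:main} applies with $m=n-1$. By \cite{MNW}, for every $n$ there is a Liouville domain diffeomorphic to the product of an interval and a closed $(2n-1)$-manifold. It violates condition (3) whenever $m<n-1$.
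\end{proof}

\section{Stabilization is necessary}\label{sec:counter}

In this section we prove Theorem~\ref{thm:counter}. We show that in a suitable cover of our domain, Lagrangian disks can be translated out of reach of their own Reeb chords. For the cocores of a Weinstein structure, this is incompatible with nonzero symplectic cohomology.

\subsection{Floer-theoretic input}
We work over a field, with Liouville domains whose first Chern class vanishes. We use the following results.

\begin{enumerate}
\item[(F1)] For Lagrangian disks $L,L'$ with Legendrian boundary, the wrapped Floer cohomology $HW(L,L')$ splits according to homotopy classes of paths from $L$ to $L'$. A summand vanishes if its class contains no intersection point and no Reeb chord from $\partial L$ to $\partial L'$. An isotopy of $L'$ through such disks induces an isomorphism compatible with the splitting. Finally, $HW(L,L)$ is a unital ring whose unit lies in the summand of the constant paths \cite{AS,GPS}.

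\item[(F2)] For a generic Weinstein domain $Z$, the open-closed map from the Hochschild homology of the wrapped category of its Lagrangian cocores to $SH^*(Z)$ is an isomorphism (\cite[Theorem 1.4]{CDGG}; see also \cite{GPS}). In particular, if $HW(L,L)=0$ for every cocore $L$, then $SH^*(Z)=0$.

\item[(F3)] If $SH^*(Z)\neq0$ and $SH^*(Z')\neq0$, then $SH^*(Z\times Z')\neq0$, by the K\"unneth formula \cite{Oan}. If no closed Reeb orbit of $\partial Z$ is contractible in $Z$, then $H^*(Z)$ is a summand of $SH^*(Z)$, which is therefore nonzero.

\item[(F4)] Ramanujam's affine surface is the completion of a contractible $4$-dimensional Weinstein domain $R$ with $SH^*(R)\neq0$ (\cite[Section 5]{Sei}, building on \cite{SS}).
\end{enumerate}

\subsection{The domains}
Let $A\in\mathrm{SL}(2,\Z)$ have eigenvalues $a^{-1}>1>a>0$, and choose linear coordinates on $\R^2$ in which $A(x_1,x_2)=(a^{-1}x_1,ax_2)$. Consider
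\[
P=\{(p_1,p_2,x_1,x_2)\in\R^4:p_2>0\},\qquad\lambda=p_1\,dx_1+p_2\,dx_2.
\]
The group $\Gamma=\Z^2\rtimes_A\Z$ acts freely and properly on $P$, preserving $\lambda$. Here $\Z^2$ acts by lattice translations of $x$, and the generator of $\Z$ acts by $(p_1,p_2,x)\mapsto(ap_1,a^{-1}p_2,Ax)$. The function $p_1p_2$ is invariant, and $P/\Gamma$ is the completion of the Liouville domain
\[
W_A=\{|p_1p_2|\leq1\}/\Gamma.
\]
This is the $4$-dimensional torus bundle domain of \cite{Mit,Hua,BC}. It is the product of an interval with the mapping torus of $A$, and its first Chern class vanishes.

The Reeb vector field of $\partial W_A$ lifts to $\frac1{2p_1}\partial_{x_1}+\frac1{2p_2}\partial_{x_2}$, which has no closed orbits in $P$. By (F3), every finite cover of $W_A$ has nonzero symplectic cohomology.

\subsection{Displacing the cocores}

\begin{proposition}\label{prop:counter}
If $B$ is a Liouville domain with $c_1(B)=0$ and $SH^*(B)\neq0$, then $W_A\times B$ is not of Weinstein type.
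\end{proposition}

\begin{proof}
Choose a smooth function $f\geq0$ on the completion $\widehat B$ which is nondecreasing along the Liouville flow, is at most $1$ on $B$, and equals the radial coordinate $\rho\geq1$ on the cylindrical end. Put
\[
F=(p_1p_2)^2+f\colon P\times\widehat B\to\R.
\]
This function descends to a proper function on $(P/\Gamma)\times\widehat B$, and its derivative along the Liouville vector field is positive where $F>1$. So for each $c>1$, the quotient $Z$ of $\widetilde Z=\{F\leq c\}$ by $\Gamma$ is a Liouville domain with the same completion as $W_A\times B$. The Reeb vector field of $\partial\widetilde Z$ is a positive multiple of the Hamiltonian vector field $X_F$ defined by $\iota_{X_F}\omega=-dF$, and
\begin{equation}\label{eq:monotone}
dx_2(X_F)=\frac{\partial F}{\partial p_2}=2p_1^2p_2\geq0.
\end{equation}
The translations $T_t\colon x_2\mapsto x_2-t$ preserve both $\widetilde Z$ and its Liouville form.

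Suppose that $W_A\times B$ is of Weinstein type. Then its completion is identified with that of a generic Weinstein domain by an exact symplectomorphism which preserves the Liouville forms outside a compact set \cite[Proposition 11.8]{CE}. For large $c$, the cocores become finitely many Lagrangian disks $L_j\subset Z$ with Legendrian boundary. Choose a lift $\widetilde L_j\subset\widetilde Z$ of each. These lifts are compact, so for some $t_0>0$ and all $j$ we have
\[
\max_{T_{t_0}(\widetilde L_j)}x_2<\min_{\widetilde L_j}x_2.
\]
Thus $\widetilde L_j$ and $T_{t_0}(\widetilde L_j)$ are disjoint, and by \eqref{eq:monotone} no Reeb chord runs from the first to the second.

The union of the disks $T_t(\widetilde L_j)$, over all $j$ and all $t\in[0,t_0]$, is compact. It therefore meets only finitely many of its translates under $\Gamma$. The group $\Gamma$ is polycyclic, hence residually finite. So there is a normal subgroup $\Gamma'$ of finite index such that this union embeds in the finite cover $Z'=\widetilde Z/\Gamma'$.

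Fix $j$, and let $L^t\subset Z'$ be the image of $T_t(\widetilde L_j)$. This is an isotopy of embedded Lagrangian disks with Legendrian boundary. By (F1), it identifies the summand of $HW(L^0,L^0)$ containing the unit with a summand of $HW(L^0,L^{t_0})$. The paths in the class of the latter summand lift to paths from $\widetilde L_j$ to $T_{t_0}(\widetilde L_j)$. This class contains no intersection point and no Reeb chord, so the summand is zero. Hence the unit vanishes, and $HW(L^0,L^0)=0$.

Since $Z'\to Z$ is a regular cover, the same holds for every lift of every $L_j$ to $Z'$. These lifts are the cocores of the lifted Weinstein structure, so $SH^*(Z')=0$ by (F2). On the other hand, the completion of $Z'$ is $(P/\Gamma')\times\widehat B$, and both factors have nonzero symplectic cohomology. This contradicts (F3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Let $B=R\times(D^*S^1)^{n-4}$, where $D^*S^1$ is the unit codisk bundle of the circle. Then $c_1(B)=0$, and $SH^*(B)\neq0$ by (F3) and (F4). By Proposition~\ref{prop:counter}, the $2n$-dimensional domain $W_A\times B$ is not of Weinstein type. Since $R$ is contractible, this domain is homotopy equivalent to the product of the mapping torus of $A$ with $T^{n-4}$, a closed manifold of dimension $n-1$.
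\end{proof}

\end{document}
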